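\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bV}{\mathbf V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cl}[1]{\|#1\|_{\rm Cl}}
\newcommand{\eps}{\varepsilon}

\title{Matching bounds for joint eigenvalues,\\ independent of the number of matrices}
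\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The optimal matching distance between the joint eigenvalues of two commuting $m$-tuples of self-adjoint matrices is shown to be at most an absolute constant times the norm of the Clifford operator of their difference. This removes the dependence on $m$ from Pryde's extension of the Bhatia--Davis--McIntosh theorem. The corresponding inequality for spectral subspaces, on which the classical proof rests, has no absolute constant. We derive the matching bound instead from an estimate for the change in the number of joint eigenvalues lying in an arbitrary region.
\end{abstract}

\section{Introduction}

Weyl's inequality says that the eigenvalues of two self-adjoint matrices $A$ and $B$ can be paired within distance $\|A-B\|$. Its extension to several commuting matrices has a long history \cite{BB,BDK,BDM,El,Hol,MPR,P1,P2}. Explicitly, let $\bA=(A_1,\dots,A_m)$ and $\bB=(B_1,\dots,B_m)$ be two tuples of $n\times n$ self-adjoint matrices, each consisting of pairwise commuting matrices. Their joint eigenvalues $\lambda_i(\bA)$ and $\lambda_i(\bB)$ are points of Euclidean space $\R^m$, and one wants to bound
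\[
d(\bA,\bB)=\min_{\pi\in S_n}\ \max_{1\le i\le n}\ |\lambda_i(\bA)-\lambda_{\pi(i)}(\bB)| .
\]
Following McIntosh and Pryde \cite{MP,P1}, the perturbation is measured by the norm of its Clifford operator,
\[
\cl{\bA-\bB}=\Big\|\sum_{j=1}^m\gamma_j\otimes(A_j-B_j)\Big\| ,
\]
where $\gamma_1,\dots,\gamma_m$ are anticommuting self-adjoint unitaries. For $m=1$ this is the spectral norm. For $m=2$ it is the spectral norm of the difference of the normal matrices $A_1+iA_2$ and $B_1+iB_2$.

Three classical types of bounds have been carried over to tuples. Bounds of \emph{Bauer--Fike type} place each joint eigenvalue of $\bB$ near some joint eigenvalue of $\bA$, and ignore multiplicities \cite{P1}. Bounds of \emph{Hoffman--Wielandt type} give a pairing, but use the Frobenius norm \cite{BB,El}. For self-adjoint tuples both hold with constant one, whatever the value of $m$. Bounds of \emph{Weyl type} give a pairing and use the spectral norm:
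\begin{equation}\label{eq:pryde}
d(\bA,\bB)\le e_m\,\cl{\bA-\bB}.
\end{equation}
We write $e_m$ for the least constant that works for all $n$. Thus $e_1=1$. Bhatia, Davis and McIntosh \cite{BDM} proved that $e_2$ is finite. It is known that $1<e_2<2.91$ \cite{BDK,Hol}; see \cite{Tang} for a recent account. Pryde \cite{P2} proved \eqref{eq:pryde} for every $m$, with a constant that depends on $m$ (see also \cite[Section 2.2]{LV}). This leaves the question of whether the dependence is real, that is, whether the sequence $(e_m)$ is bounded. To our knowledge, the question has remained open.

In this paper we show that $(e_m)$ is bounded: $e_m\le 10^7$ for all $m$. The numerical value has not been optimized, and for small $m$ the classical constants are better. The classical method cannot give this result. It deduces \eqref{eq:pryde} from a $\sin\Theta$ theorem for joint spectral subspaces \cite{BDM,MPR}, and the constant in any such theorem is at least $2\sqrt m/\pi$. We therefore compare dimensions of spectral subspaces without comparing the subspaces themselves. The comparison is made through an index, which is bounded by an absolute multiple of the size of the matrices.

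Section \ref{sec:prel} fixes the notation and recalls the basic properties of the Clifford norm. Section \ref{sec:main} contains the main results and has three parts. In Section \ref{sec:index} we define the index. In Section \ref{sec:count} we use it to compare the numbers of joint eigenvalues of $\bA$ and $\bB$ in a region. In Section \ref{sec:match} we prove the matching bound, give an example that separates it from the subspace bound, and discuss related work. The analytic result behind the index is proved in the Appendix (Section \ref{sec:app}).

\section{Preliminaries}\label{sec:prel}

\noindent\textbf{Notation and terminology.} We write $\cH(n)$ for the real space of self-adjoint $n\times n$ matrices. The spectral norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_2$. We use $\tr$ for the trace of a matrix and $\Tr$ for the trace on an infinite dimensional space. A \emph{commuting tuple} is an element $\bA\in\cH(n)^m$ whose entries commute. It has an orthonormal basis of joint eigenvectors, with joint eigenvalues $\lambda_1(\bA),\dots,\lambda_n(\bA)\in\R^m$. For $\Omega\subset\R^m$, the orthogonal projection onto the span of the joint eigenvectors with eigenvalue in $\Omega$ is denoted $E_\bA(\Omega)$. Finally, $\erf(s)=\frac2{\sqrt\pi}\int_0^se^{-u^2}du$.

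\begin{definition}
A \emph{Clifford system} is a family of self-adjoint matrices $\gamma_1,\dots,\gamma_m$ with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}I$. For $\bV\in\cH(n)^m$ we set $\cl{\bV}=\|\sum_j\gamma_j\otimes V_j\|$.
\end{definition}

Up to unitary equivalence and a common change of sign, there is only one irreducible Clifford system of length $m$. Hence $\cl{\bV}$ does not depend on the system chosen.

\begin{remark}\label{rem:cl}
Let $\bV\in\cH(n)^m$.
\begin{enumerate}
\item The square of $\sum_j\gamma_j\otimes V_j$ is $I\otimes\sum_jV_j^2+\sum_{j<k}\gamma_j\gamma_k\otimes[V_j,V_k]$, and $\tr\gamma_j\gamma_k=0$ for $j\ne k$. Taking the normalized partial trace gives the first of the inequalities
\[
\Big\|\sum_jV_j^2\Big\|\le\cl{\bV}^2\le\Big\|\sum_jV_j^2\Big\|+\sum_{j<k}\|[V_j,V_k]\| ,
\]
and the second is the triangle inequality.
\item If $Y\in\cH(n)$, then $\cl{(i[V_j,Y])_j}\le2\|Y\|\,\cl{\bV}$.
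\item If $P$ is an orthogonal projection, then $\cl{(PV_jP)_j}\le\cl{\bV}$.
\end{enumerate}
\end{remark}

\begin{remark}\label{rem:hall}
As in \cite{BDM}, matchings will come from Hall's marriage theorem. It shows that $d(\bA,\bB)\le R$ provided that, for every nonempty $J\subset\{1,\dots,n\}$, at least $|J|$ joint eigenvalues of $\bB$ lie within distance $R$ of $\{\lambda_i(\bA):i\in J\}$. Joint eigenvalues are always counted with multiplicity.
\end{remark}

\section{Main results}\label{sec:main}

We first attach an index to certain matrices that almost commute with $\bA$. We then apply it to a spectral symmetry of $\bB$, and finally verify the condition of Remark \ref{rem:hall}. The only non-elementary ingredient is Theorem \ref{thm:phi}, whose proof is postponed to Section \ref{sec:app}.

\begin{setting}\label{set}
Let $\bA\in\cH(n)^m$ be a commuting tuple.
\begin{enumerate}
\item For $x\in\R^m$ we put $Q_x=\sum_j(A_j-x_jI)^2$.
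\item For $Y\in\cH(n)$ we put $\nabla_jY=i[A_j,Y]\in\cH(n)$ and $\ell(Y)=\cl{(\nabla_jY)_j}$.
\item For $t\ge0$ and $Y\in\cH(n)$, we let $g(t,Y)$ be the largest $g\ge0$ such that
\[
t^2Q_x+Y^2\ge g^2I\qquad\text{for every }x\in\R^m .
\]
\end{enumerate}
\end{setting}

The number $g(t,Y)$ can be large even if $Y$ is singular. It only requires $Y$ to be bounded below on approximate joint eigenvectors of $\bA$.

\subsection{An index bounded by the size of the matrices}\label{sec:index}

The next result deforms the smoothed signature $\tr\erf(Y)$ by means of a parameter $t$. Its essential feature is that $m$ does not appear in the estimates.

\begin{theorem}\label{thm:phi}
To each commuting tuple $\bA\in\cH(n)^m$ one can assign a smooth function $\Phi=\Phi_\bA:[0,\infty)\times\cH(n)\to\R$ with the following properties.
\begin{enumerate}
\item $\Phi(0,Y)=\tr\erf(Y)$.
\item $\Phi_{\bA\oplus\bA'}(t,Y\oplus Y')=\Phi_\bA(t,Y)+\Phi_{\bA'}(t,Y')$.
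\item If $\partial_Z$ denotes the derivative with respect to $Y$ in the direction $Z\in\cH(n)$, then
\[
|\partial_Z\Phi(t,Y)|\le5n\,\|Z\|\,e^{\,t\ell(Y)-g(t,Y)^2/80},\qquad
|\partial_t\Phi(t,Y)|\le5n\,\ell(Y)\,e^{\,t\ell(Y)-g(t,Y)^2/80}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
See Section \ref{sec:app}.
\end{proof}

\begin{definition}\label{def:adm}
Fix $\eps>0$ and put $\sigma=1280\,\eps$. In Setting \ref{set}, we call $Y\in\cH(n)$ \emph{admissible} if
\[
\|Y\|\le1,\qquad \ell(Y)\le2\eps,\qquad Q_x+\sigma^2Y^2\ge\frac{\sigma^2}4\,I\quad\text{for every }x\in\R^m .
\]
\end{definition}

\begin{proposition}\label{prop:ind}
If $Y$ is admissible, then the limit $\ind(Y)=\lim_{t\to\infty}\Phi(t,t\sigma Y)$ exists. Moreover:
\begin{enumerate}
\item $|\ind(Y)|\le115\,n$.
\item If $(1-s)Y_0+sY_1$ is admissible for every $s\in[0,1]$, then $\ind(Y_0)=\ind(Y_1)$.
\item If $Y^2=I$, then $\ind(Y)=\tr Y$.
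\item If an orthogonal decomposition of $\C^n$ reduces both $\bA$ and $Y$, then the summands of $Y$ are admissible for the summands of $\bA$, and $\ind(Y)$ is the sum of their indices.
\end{enumerate}
\end{proposition}

\begin{proof}
For admissible $Y$ we have $t\,\ell(t\sigma Y)\le2t^2\sigma\eps=t^2\sigma^2/640$ and $g(t,t\sigma Y)^2\ge t^2\sigma^2/4$. At the point $(t,t\sigma Y)$, the exponential in Theorem \ref{thm:phi} is therefore at most $e^{-t^2\sigma^2/640}$. It follows that
\[
\int_0^\infty\Big|\frac d{dt}\Phi(t,t\sigma Y)\Big|\,dt\le5n\int_0^\infty(\sigma+2t\sigma\eps)\,e^{-t^2\sigma^2/640}\,dt=5n\Big(\sqrt{160\pi}+\frac12\Big)\le115\,n .
\]
Since $\Phi(0,0)=0$, the limit exists and item 1 holds. In the situation of item 2, the same bound for the exponential gives
\[
|\Phi(t,t\sigma Y_1)-\Phi(t,t\sigma Y_0)|\le10\,n\,t\sigma\,e^{-t^2\sigma^2/640},
\]
which tends to zero. Item 4 follows from item 2 of Theorem \ref{thm:phi}.

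To prove item 3, let $0\le s\le t$ and $\mu\ge t\sigma$. Then $s\,\ell(\mu Y)\le\mu^2/640$ and $g(s,\mu Y)\ge\mu$, so the exponential at $(s,\mu Y)$ is at most $e^{-\mu^2/100}$. We move from $(t,t\sigma Y)$ to $(t,\mu Y)$ and then to $(0,\mu Y)$, obtaining
\[
|\Phi(t,t\sigma Y)-\tr\erf(\mu Y)|\le5n\int_{t\sigma}^\infty e^{-u^2/100}\,du+10\,n\,t\,\eps\mu\,e^{-\mu^2/100}.
\]
Now let $\mu\to\infty$ and then $t\to\infty$.
\end{proof}

\subsection{The number of joint eigenvalues in a region}\label{sec:count}

Given a $1$-Lipschitz function $\phi:\R^m\to\R$, we write
\[
n_\bA(r)=\#\{i:\phi(\lambda_i(\bA))\le r\},\qquad r\in\R .
\]
The following theorem bounds the change of this count by the number of joint eigenvalues near the level $\phi=r$. Any closed region, however irregular, is of the form $\{\phi\le r\}$.

\begin{theorem}\label{thm:count}
Let $\bA,\bB\in\cH(n)^m$ be commuting tuples and let $\delta=30720\,\cl{\bA-\bB}$. For every $1$-Lipschitz function $\phi$ and every $r\in\R$,
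\begin{equation}\label{eq:count}
|n_\bA(r)-n_\bB(r)|\le58\,\big(n_\bA(r+\delta)-n_\bA(r-\delta)\big).
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $\eps=\cl{\bA-\bB}>0$. We use Definition \ref{def:adm} with this $\eps$, so that $\delta=24\sigma$. Put
\[
P_+=E_\bA(\{\phi\le r-\delta\}),\qquad P_-=E_\bA(\{\phi>r+\delta\}),\qquad\Pi=I-P_+-P_-,
\]
\[
Y_0=2E_\bB(\{\phi\le r\})-I,\qquad Y_1=P_++\Pi Y_0\Pi-P_- .
\]
We claim that $Y_s=(1-s)Y_0+sY_1$ is admissible for $0\le s\le1$. Clearly $\|Y_s\|\le1$. Since $Y_0$ commutes with $\bB$, we have $\nabla_jY_0=i[A_j-B_j,Y_0]$. Also $\nabla_jY_1=\Pi(\nabla_jY_0)\Pi$. Hence $\ell(Y_s)\le2\eps$ by Remark \ref{rem:cl}.

For the third condition, fix $x\in\R^m$ and a unit vector $v$. For $w\in\C^n$ write
\[
\rho_\bA(w)=\Big(\sum_j\|(A_j-x_j)w\|^2\Big)^{1/2},
\]
and define $\rho_\bB$ in the same way. By Remark \ref{rem:cl}, $|\rho_\bA(w)-\rho_\bB(w)|\le\eps\|w\|$. Moreover, if $\dist(x,\Omega)\ge\delta/2$, then
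\begin{equation}\label{eq:cheb}
\|E_\bA(\Omega)w\|\le2\rho_\bA(w)/\delta,\qquad\|E_\bB(\Omega)w\|\le2\rho_\bB(w)/\delta .
\end{equation}
Let $\rho=\rho_\bA(v)$. We must show that $\rho^2+\sigma^2\|Y_sv\|^2\ge\sigma^2/4$, so we may assume $\rho\le\sigma/2$. As $\|Y_0v\|=1$ and $\rho+\eps\le\sigma$, it is enough to prove that
\begin{equation}\label{eq:close}
\|(Y_1-Y_0)v\|\le12(\rho+\eps)/\delta ,
\end{equation}
because the right-hand side is at most $1/2$.

Suppose first that $|\phi(x)-r|\le\delta/2$. Then \eqref{eq:cheb} applies to the projection $I-\Pi$. We have
\[
Y_1-Y_0=(P_+-P_-)-\Pi Y_0(I-\Pi)-(I-\Pi)Y_0 ,
\]
and $\rho_\bA(Y_0v)\le\rho_\bB(Y_0v)+\eps=\rho_\bB(v)+\eps\le\rho+2\eps$. So the left-hand side of \eqref{eq:close} is at most $2(3\rho+2\eps)/\delta$.

Suppose next that $\phi(x)<r-\delta/2$. Then \eqref{eq:cheb} applies to $P_-$ and to $(I-Y_0)/2$. We have
\[
Y_1-Y_0=(I-Y_0)-\Pi(I-Y_0)\Pi-2P_- ,
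\]
and both $\rho_\bB(v)$ and $\rho_\bB(\Pi v)$ are at most $\rho+\eps$. So the left-hand side of \eqref{eq:close} is at most $(8(\rho+\eps)+4\rho)/\delta$. The case $\phi(x)>r+\delta/2$ is the same, with $P_+$ and $I+Y_0$ in place of $P_-$ and $I-Y_0$. This proves the claim.

Let $k=\tr\Pi=n_\bA(r+\delta)-n_\bA(r-\delta)$. The projections $P_+$, $\Pi$ and $P_-$ reduce both $\bA$ and $Y_1$. Proposition \ref{prop:ind} gives
\[
2n_\bB(r)-n=\tr Y_0=\ind(Y_0)=\ind(Y_1)=\tr P_+-\tr P_-+\iota ,
\]
where $\iota$ is the index of $\Pi Y_0\Pi$ on the range of $\Pi$. This range has dimension $k$, so $|\iota|\le115k$. Thus
\[
2n_\bB(r)=n_\bA(r-\delta)+n_\bA(r+\delta)+\iota .
\]
Since $|2n_\bA(r)-n_\bA(r-\delta)-n_\bA(r+\delta)|\le k$, inequality \eqref{eq:count} follows.
\end{proof}

\subsection{The optimal matching distance}\label{sec:match}

We can now answer the question raised in the Introduction.

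\begin{theorem}\label{thm:main}
For all $m,n\ge1$ and all commuting tuples $\bA,\bB\in\cH(n)^m$,
\[
d(\bA,\bB)\le10^7\,\Big\|\sum_{j=1}^m\gamma_j\otimes(A_j-B_j)\Big\| .
\]
\end{theorem}

\begin{proof}
Let $\delta$ be as in Theorem \ref{thm:count}, let $q=58$, and let $R=4q\delta\le10^7\cl{\bA-\bB}$. Fix a nonempty set $J$ of indices and let $\phi$ be the distance to $\{\lambda_i(\bA):i\in J\}$. Then $n_\bA(0)\ge|J|$. By Remark \ref{rem:hall}, it suffices to show that $n_\bB(R)\ge n_\bA(0)$.

Suppose that $n_\bB(R)\le n_\bA(0)-1$. For $0\le k\le2q$ put
\[
u_k=n_\bA(2k\delta)-n_\bA(0),\qquad v_k=n_\bB(R)-n_\bB(2k\delta).
\]
These numbers are nonnegative, $(u_k)$ is nondecreasing and $(v_k)$ is nonincreasing. For $1\le k\le2q$ and $r=(2k-1)\delta$, we have $n_\bA(r)-n_\bB(r)\ge u_{k-1}+v_k+1$. We apply Theorem \ref{thm:count} once as stated and once with $\bA$ and $\bB$ exchanged:
\[
u_{k-1}+v_k+1\le q\,(u_k-u_{k-1}),\qquad u_{k-1}+v_k+1\le q\,(v_{k-1}-v_k).
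\]
Summing the first inequality over $1\le k\le q$ gives $v_q+1\le u_q$. Summing the second over $q<k\le2q$ gives $u_q\le v_q$. This is a contradiction.
\end{proof}

\begin{corollary}
Let $\bA,\bB\in\cH(n)^m$ be commuting tuples and let $V_j=A_j-B_j$. Then
\[
d(\bA,\bB)^2\le10^{14}\Big(\Big\|\sum_jV_j^2\Big\|+\sum_{j<k}\|[V_j,V_k]\|\Big).
\]
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:main} with item 1 of Remark \ref{rem:cl}.
\end{proof}

Theorem \ref{thm:main} also covers commuting $m$-tuples of normal matrices, with the same constant: one applies it to the $2m$-tuples of real and imaginary parts.

The next example shows that joint spectral subspaces are much less stable than joint eigenvalues.

\begin{example}\label{ex}
Let $\vartheta=\pi/m$ and
\[
Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Z'=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\ \sin\vartheta&-\cos\vartheta\end{pmatrix}.
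\]
On $(\C^2)^{\otimes m}$, let $A_j$ and $B_j$ act as $Z$ and $Z'$ on the $j$-th factor. The differences $A_j-B_j$ commute, and their squares equal $4\sin^2(\vartheta/2)I$. Hence $\cl{\bA-\bB}\le\pi/\sqrt m$.

Both joint spectra equal $\{\pm1\}^m$. Let $\Omega_\pm$ consist of the points of this set whose coordinates have product $\pm1$, so that $\dist(\Omega_+,\Omega_-)=2$. Put $S=A_1\cdots A_m$ and $S'=B_1\cdots B_m$. The vector $y=(1,i)^T$ satisfies $ZZ'y=e^{i\vartheta}y$ and $Zy\perp y$. So $w=y^{\otimes m}$ satisfies $S'w=-Sw$ and $Sw\perp w$. The nonzero vector $v=w+Sw$ then satisfies $Sv=v$ and $S'v=-v$. Therefore
\[
\|E_\bA(\Omega_+)E_\bB(\Omega_-)\|=1 .
\]
\end{example}

\begin{remark}[Comparison with earlier results]
The method of \cite{BDM} starts from a subspace estimate, obtained for tuples in \cite{MPR}. In terms of the Clifford norm, such an estimate reads
\[
\dist(\Omega,\Omega')\,\|E_\bA(\Omega)E_\bB(\Omega')\|\le c_m\,\cl{\bA-\bB}.
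\]
Hall's theorem then gives $e_m\le c_m$. Example \ref{ex} shows that $c_m\ge2\sqrt m/\pi$ for any valid choice of $c_m$. Thus no improvement of the subspace estimate could yield Theorem \ref{thm:main}. Since $e_m$ is nondecreasing in $m$, Holbrook's example \cite{Hol} and Theorem \ref{thm:main} give $1<e_m\le10^7$ for all $m\ge2$. We do not know the value of $\sup_me_m$. We make no claim that an absolute constant exists for the smaller norm $\|\sum_j(A_j-B_j)^2\|^{1/2}$; the Clifford norm enters through \eqref{eq:F} below.
\end{remark}

\begin{remark}[Origin of the tools]
The function $\Phi$ is a regularized eta invariant, and its variation formula is classical \cite{APS,Ge}. It is built from Witten's supersymmetric oscillator \cite{Wi}. This oscillator is also the tool by which Higson, Kasparov and Trout \cite{HKT} and Yu \cite{Yu} carry $K$-theory to infinite dimensional Euclidean space. Indices of almost commuting tuples under a gap condition like that of Definition \ref{def:adm} appear in Loring's work \cite{Lo}. Lemma \ref{lem:decay} uses the skew information of Wigner and Yanase \cite{WY}, in a sum rule argument of the kind found in \cite{DLS}. Poisson expansions like the one in Lemma \ref{lem:parity} are standard for quantum spin systems \cite{AN}. What we add is the uniform estimate in item 3 of Theorem \ref{thm:phi} and its use for matching.
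\end{remark}

\section{Appendix}\label{sec:app}

We begin with the trace inequalities that we need. For the first group see \cite{Si}; item 3 follows from the Trotter product formula and H\"older's inequality for Schatten norms.

\begin{theorem}\label{thm:trace}
Let $S$ be self-adjoint, with $e^{-\beta S}$ of trace class for every $\beta>0$. Let $T$ be bounded and self-adjoint.
\begin{enumerate}
\item The map $T\mapsto\log\Tr e^{-S-T}$ is convex and nonincreasing.
\item $\Tr e^{-S-T}\le\Tr(e^{-S}e^{-T})$ (the Golden--Thompson inequality).
\item Let $L=S+iT$, let $W_1,\dots,W_k$ be contractions, and let $s_0,\dots,s_k\ge0$ have sum $1$. Then
\[
|\Tr(e^{-s_0L}W_1e^{-s_1L}\cdots W_ke^{-s_kL})|\le\Tr e^{-S}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Lemmas 3.4 and 4.3]{Tr}}]\label{thm:gauss}
If $S_1,\dots,S_m\in\cH(n)$ and $\xi_1,\dots,\xi_m$ are independent standard normal variables, then
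\[
\mathbb E\,\tr e^{\sum_j\xi_jS_j}\le\tr e^{\frac12\sum_jS_j^2}.
\]
\end{theorem}

\medskip\noindent\textbf{The oscillator.}
Let $\mathcal G$ be the $L^2$ space of the standard Gaussian measure on $\R^m$, with variable $p$. Put $b_j=\partial/\partial p_j$. Then $b_j^*=p_j-b_j$ and $[b_j,b_k^*]=\delta_{jk}$. The operator $N=\sum_jb_j^*b_j$ on $\mathcal G$ satisfies $\Tr e^{-\beta N}=(1-e^{-\beta})^{-m}$. We write $\zeta=(1-e^{-1})^{-m}$. By Mehler's formula, every bounded measurable matrix function $M(p)$ satisfies
\begin{equation}\label{eq:mehler}
\Tr\big(e^{-N}M\big)=\zeta\;\mathbb E\,\tr M(\xi),
\end{equation}
where $\xi$ is a centered Gaussian vector with covariance $\coth(\frac12)\,I$.

Let $\Lambda$ be the exterior algebra of $\C^m$, of dimension $2^m$, with annihilation operators $f_j$. Thus $f_jf_k+f_kf_j=0$ and $f_jf_k^*+f_k^*f_j=\delta_{jk}$. Put
\[
\Gamma_j=1-2f_j^*f_j,\qquad\Gamma=\Gamma_1\cdots\Gamma_m,\qquad N_f=\sum_jf_j^*f_j=\frac m2-\frac12\sum_j\Gamma_j .
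\]
The operators $\Gamma_j$ and $\Gamma$ are self-adjoint unitaries, and $\Gamma$ anticommutes with every $f_j$ and $f_j^*$. The operators $\chi_j=\Gamma(f_j-f_j^*)$ form a Clifford system.

We adopt Setting \ref{set} and work on $\Lambda\otimes\mathcal G\otimes\C^n$, omitting identity factors. For $t\in\R$ and $Y\in\cH(n)$ define
\[
a_j=b_j+itA_j,\qquad N_t=\sum_ja_j^*a_j,\qquad D_t=\sum_j(f_j^*a_j+f_ja_j^*),\qquad H=D_t+\Gamma Y .
\]
Because the $A_j$ commute, the unitary $U=\exp(it\sum_jp_jA_j)$ satisfies $U^*b_jU=a_j$. Hence $[a_j,a_k^*]=\delta_{jk}$, $N_t=U^*NU$ and $D_t^2=N_t+N_f$. On the other hand,
\[
D_t=D_0+it\sum_j(f_j^*-f_j)A_j ,
\]
and $D_t$ anticommutes with $\Gamma$. Therefore
\begin{equation}\label{eq:F}
H^2=K+N_f+F,\qquad K=N_t+Y^2,\qquad F=t\sum_j\chi_j\nabla_jY,\qquad\|F\|=|t|\,\ell(Y).
\end{equation}
We regard $N_t$ and $K$ as operators on $\mathcal G\otimes\C^n$, and traces of expressions that do not involve $\Lambda$ are taken over that space.

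The operators $b_j$, $b_j^*$ and $p_j$ are bounded relative to $N^{1/2}$. So $K$ and $H^2$ are self-adjoint on the domain of $N$, have discrete spectrum, and generate trace class semigroups. The commutation relations used below hold on polynomials. They extend by continuity, as identities between forms, to the domain of $N$, which contains all the eigenvectors that we use.

The first lemma shows that the gap $g(t,Y)$ makes the partition function of $K$ exponentially smaller than that of $N_t$, at a rate that does not depend on $m$.

\begin{lemma}\label{lem:decay}
For $t\ge0$ and $Y\in\cH(n)$ we have $\Tr e^{-K}\le\zeta\,n\,e^{-g(t,Y)^2/40}$.
\end{lemma}

\begin{proof}
Let $\theta(u)=u/(e^u-1)$. We first check that, for $0<\beta\le1$ and $u\in\R$,
\begin{equation}\label{eq:scalar}
\theta(u)-\theta(\beta)-\theta'(\beta)(u-\beta)\ \ge\ \frac1{40}\,(u-\beta)^2\,\frac{\tanh(u/4)}u .
\end{equation}
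With $v=u/2$ we have
\[
\theta''(u)=\frac{v\cosh v-\sinh v}{2\sinh^3v}\ge\frac16\Big(\frac v{\sinh v}\Big)^3 .
\]
So $\theta$ is convex and $\theta''\ge1/10$ on $[-2,2]$. Put $r=|u-\beta|$. By Taylor's formula, the left-hand side of \eqref{eq:scalar} is at least $r\min(r,1)/20$. On the other hand, $\tanh(u/4)/u\le\min(1/4,1/|u|)$, and $|u|\ge r/2$ when $r\ge2$. Hence $r^2\tanh(u/4)/u\le2r\min(r,1)$, and \eqref{eq:scalar} follows.

Fix $0<\beta\le1$ and let $\omega=e^{-\beta K}/\Tr e^{-\beta K}$. Choose an orthonormal eigenbasis of $K$, with eigenvalues $E_k$. Let $w_k$ be the corresponding eigenvalues of $\omega$, and put $\Delta_{kl}=E_l-E_k$. Then $w_k=w_l\,e^{\beta\Delta_{kl}}$.

Fix $j$, and let $a_{kl}$ and $b_{kl}$ be the matrix entries of $a_j$ and $b_j$. From $[b_j,K]=a_j$ we get
\[
a_{kl}=\Delta_{kl}\,b_{kl},\qquad it\,(A_j)_{kl}=(\Delta_{kl}-1)\,b_{kl}.
\]
We take the expectation in $\omega$ of the relations $[a_j,b_j^*]=1$ and $[a_j,a_j^*]=1$:
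\[
\sum_{k,l}(w_k-w_l)\,\Delta_{kl}\,|b_{kl}|^2=1,\qquad\sum_{k,l}(w_k-w_l)\,\Delta_{kl}^2\,|b_{kl}|^2=1 .
\]
These sums converge absolutely, since $\sum_kw_k(1+E_k)<\infty$. The terms of the first sum are nonnegative. Place the mass $(w_k-w_l)\Delta_{kl}|b_{kl}|^2$ at the point $u=\beta\Delta_{kl}$. This defines a probability measure $\nu$ on $\R$, and its mean is $\beta$ by the second identity. In terms of $\nu$,
\begin{align*}
\Tr(\omega\,a_j^*a_j)&=\sum_{k,l}w_l\,\Delta_{kl}^2\,|b_{kl}|^2=\frac1\beta\int\theta(u)\,d\nu(u),\\
t^2\,\|[A_j,\omega^{1/2}]\|_2^2&=\sum_{k,l}(\sqrt{w_k}-\sqrt{w_l})^2(\Delta_{kl}-1)^2|b_{kl}|^2=\frac1\beta\int(u-\beta)^2\,\frac{\tanh(u/4)}u\,d\nu(u).
\end{align*}
Integrating \eqref{eq:scalar} against $\nu$ gives
\begin{equation}\label{eq:skew}
\Tr(\omega\,a_j^*a_j)-\frac1{e^\beta-1}\ \ge\ \frac{t^2}{40}\,\|[A_j,\omega^{1/2}]\|_2^2 .
\end{equation}

Let $P_1,\dots,P_n$ be the rank one projections onto an orthonormal basis of joint eigenvectors of $\bA$. If $x=\lambda_i(\bA)$, then $[A_j,\omega^{1/2}]P_i=(A_j-x_j)\,\omega^{1/2}P_i$. The definition of $g=g(t,Y)$ therefore gives
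\begin{equation}\label{eq:gap}
t^2\sum_j\|[A_j,\omega^{1/2}]\|_2^2+\Tr(\omega Y^2)
=\sum_i\Tr\big(P_i\,\omega^{1/2}\,(t^2Q_{\lambda_i(\bA)}+Y^2)\,\omega^{1/2}P_i\big)\ge g^2 .
\end{equation}
Put $\Psi(\beta)=(1-e^{-\beta})^m\Tr e^{-\beta K}$. By \eqref{eq:skew} and \eqref{eq:gap},
\[
-\frac d{d\beta}\log\Psi(\beta)=\Tr(\omega K)-\frac m{e^\beta-1}\ge\frac{g^2}{40}\qquad(0<\beta\le1).
\]
Also $\Psi(\beta)\le n$ for every $\beta>0$, because $K\ge N_t$. Hence $\Psi(1)\le n\,e^{-g^2/40}$, as claimed.
\end{proof}

The second lemma shows that the trace over $\Lambda$, weighted by $\Gamma$, cancels the factor $\zeta$.

\begin{lemma}\label{lem:parity}
Let $X$ be a bounded self-adjoint operator on $\mathcal G\otimes\C^n$, and let $r>0$. Then
\[
|\Tr(\Gamma Xe^{-H^2})|\le\frac{e^{\|F\|}}{r\,\zeta}\ \max_{-r\le s\le r}\Tr e^{-K-sX}.
\]
\end{lemma}

\begin{proof}
For $z\in\C$ put $L(z)=K+F+z\Gamma X$ and $G(z)=\Tr e^{-L(z)-N_f}$. Then $G$ is entire, and $G'(0)=-\Tr(\Gamma Xe^{-H^2})$. We expand in the bounded perturbation $-N_f=\frac12\sum_j\Gamma_j-\frac m2$:
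\[
G(z)=e^{-m/2}\sum_{k\ge0}2^{-k}\sum_{j_1,\dots,j_k}\ \int_{s_i\ge0,\ s_0+\dots+s_k=1}\Theta(z)\;ds_1\cdots ds_k ,
\]
where
\[
\Theta(z)=\Tr\big(e^{-s_0L(z)}\Gamma_{j_1}e^{-s_1L(z)}\cdots\Gamma_{j_k}e^{-s_kL(z)}\big).
\]
This expresses $G$ as the average of the entire functions $\Theta$ over a probability measure. Let $k_j$ be the number of occurrences of $j$ among $j_1,\dots,j_k$. Under this measure, $k_1,\dots,k_m$ are independent Poisson variables with mean $1/2$.

Let $M$ be the maximum in the statement. The eigenvalues $\pm1$ of $\Gamma$ each have multiplicity $2^{m-1}$. So items 3 and 1 of Theorem \ref{thm:trace} give, for $|z|\le r$,
\[
|\Theta(z)|\le e^{\|F\|}\,\Tr e^{-K-(\operatorname{Re}z)\Gamma X}\le2^me^{\|F\|}M .
\]
By Cauchy's estimate, $|\Theta'(0)|\le2^me^{\|F\|}M/r$. The uniform bound also allows us to differentiate under the average.

The self-adjoint unitary $f_j+f_j^*$ commutes with $K$, with $X$, with every $\chi_l$, and with $\Gamma_l$ for $l\ne j$. It anticommutes with $\Gamma_j$ and with $\Gamma$. Conjugating by it under the trace, we find
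\[
\Theta(z)=(-1)^{k_j}\,\Theta(-z).
\]
Hence $\Theta'(0)=0$ unless every $k_j$ is odd. That event has probability $\big((1-e^{-1})/2\big)^m=2^{-m}\zeta^{-1}$, and the lemma follows.
\end{proof}

We are now in a position to construct $\Phi$.

\begin{proof}[Proof of Theorem \ref{thm:phi}]
The operator $H-D_0$ is bounded and depends linearly on $(t,Y)\in\R\times\cH(n)$. The operator $H^2-D_0^2$ is a polynomial in $(t,Y)$ whose coefficients are bounded relative to $N^{1/2}$. By Duhamel's formula, $e^{-H^2}$ is a smooth function of $(t,Y)$ in the trace norm. Consider the one-form
\[
\alpha=\frac2{\sqrt\pi}\,\Tr\big(dH\,e^{-H^2}\big)
\]
on $\R\times\cH(n)$. Let $E$ and $E'$ be the variations of $H$ in two constant directions. In an eigenbasis of $H$, with eigenvalues $h_k$, the derivative of $\Tr(Ee^{-H^2})$ in the second direction is
\[
\sum_{k,l}E_{lk}\,E'_{kl}\ \frac{e^{-h_k^2}-e^{-h_l^2}}{h_k-h_l},
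\]
with the usual convention when $h_k=h_l$. The quotient is $O(e^{-h_k^2/2}+e^{-h_l^2/2})$, so the sum converges absolutely. It is symmetric in $E$ and $E'$. Thus $\alpha$ is closed, and we define $\Phi$ by $d\Phi=\alpha$ and $\Phi(0,0)=0$.

Item 2 follows by integrating $\alpha$ along the segment from the origin. For $t=0$ we have $H^2=N+N_f+Y^2$. The trace of $\Gamma e^{-N-N_f}$ over $\Lambda\otimes\mathcal G$ equals $1$. So $\partial_Z\Phi(0,Y)=\frac2{\sqrt\pi}\tr(Ze^{-Y^2})$, which proves item 1.

We turn to item 3, and write $\ell=\ell(Y)$ and $g=g(t,Y)$. By definition,
\begin{equation}\label{eq:dZ}
\partial_Z\Phi=\frac2{\sqrt\pi}\,\Tr(\Gamma Ze^{-H^2}).
\end{equation}
The derivative in $t$ can be put in the same form. Let $T=i\sum_jp_jA_j$ and $X_0(p)=\sum_jp_j\nabla_jY$. Then $[D_t,T]=\partial_tH$ and $[\Gamma Y,T]=-\Gamma X_0$. The commutator $[H,T]$ has zero expectation in every eigenvector of $H$. Therefore
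\begin{equation}\label{eq:dt}
\partial_t\Phi=\frac2{\sqrt\pi}\,\Tr(\Gamma X_0e^{-H^2}).
\end{equation}

Now let $X:\R^m\to\cH(n)$ be bounded and measurable, and let $s\in\R$. We use in turn items 1 and 2 of Theorem \ref{thm:trace}, Lemma \ref{lem:decay}, and \eqref{eq:mehler} applied to $Ue^{-2sX}U^*$:
\begin{align*}
\Tr e^{-K-sX}&\le\big(\Tr e^{-N_t-2Y^2}\big)^{1/2}\big(\Tr e^{-N_t-2sX}\big)^{1/2}\\
&\le\big(\Tr e^{-K}\big)^{1/2}\big(\Tr(e^{-N_t}e^{-2sX})\big)^{1/2}
\le\zeta\,e^{-g^2/80}\,\big(n\,\mathbb E\,\tr e^{-2sX(\xi)}\big)^{1/2}.
\end{align*}
Together with Lemma \ref{lem:parity} and \eqref{eq:F}, this yields, for every $r>0$,
\begin{equation}\label{eq:key}
|\Tr(\Gamma Xe^{-H^2})|\le\frac{e^{\,t\ell-g^2/80}}r\,\Big(n\max_{|s|\le r}\mathbb E\,\tr e^{2sX(\xi)}\Big)^{1/2}.
\end{equation}

For $Z\neq0$, take $X=Z$ and $r=1/(2\|Z\|)$. The maximum in \eqref{eq:key} is at most $en$. Since $4\sqrt{e/\pi}<5$, the first estimate of item 3 follows from \eqref{eq:dZ}.

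If $\ell=0$, then $X_0=0$ and the second estimate is trivial. Otherwise take $r=1/(2\ell)$, and let $X$ equal $X_0$ for $|p|\le R$ and $0$ elsewhere. By Remark \ref{rem:cl}, $\|\sum_j(\nabla_jY)^2\|\le\ell^2$. So Theorem \ref{thm:gauss} gives, for $|s|\le r$,
\[
\mathbb E\,\tr e^{2sX(\xi)}\le n+\mathbb E\,\tr e^{2sX_0(\xi)}\le n+n\,e^{\frac12\coth\frac12}\le4n .
\]
The right-hand side of \eqref{eq:key} is thus at most $4n\ell\,e^{\,t\ell-g^2/80}$. The operator $X_0e^{-H^2}$ is of trace class, so we may let $R\to\infty$. Since $8/\sqrt\pi<5$, the second estimate of item 3 follows from \eqref{eq:dt}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AN} M. Aizenman and B. Nachtergaele, \emph{Geometric aspects of quantum spin states}, Comm. Math. Phys. 164 (1994), 17--63.
\bibitem{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry. III}, Math. Proc. Cambridge Philos. Soc. 79 (1976), 71--99.
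\bibitem{BB} R. Bhatia and T. Bhattacharyya, \emph{A generalization of the Hoffman--Wielandt theorem}, Linear Algebra Appl. 179 (1993), 11--17.
\bibitem{BDK} R. Bhatia, C. Davis and P. Koosis, \emph{An extremal problem in Fourier analysis with applications to operator theory}, J. Funct. Anal. 82 (1989), 138--150.
\bibitem{BDM} R. Bhatia, C. Davis and A. McIntosh, \emph{Perturbation of spectral subspaces and solution of linear operator equations}, Linear Algebra Appl. 52/53 (1983), 45--67.
\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, \emph{Phase transitions in quantum spin systems with isotropic and nonisotropic interactions}, J. Stat. Phys. 18 (1978), 335--383.
\bibitem{El} L. Elsner, \emph{A note on the Hoffman--Wielandt theorem}, Linear Algebra Appl. 182 (1993), 235--237.
\bibitem{Ge} E. Getzler, \emph{The odd Chern character in cyclic homology and spectral flow}, Topology 32 (1993), 489--507.
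\bibitem{HKT} N. Higson, G. Kasparov and J. Trout, \emph{A Bott periodicity theorem for infinite dimensional Euclidean space}, Adv. Math. 135 (1998), 1--40.
\bibitem{Hol} J. A. Holbrook, \emph{Spectral variation of normal matrices}, Linear Algebra Appl. 174 (1992), 131--144.
\bibitem{Lo} T. A. Loring, \emph{$K$-theory and pseudospectra for topological insulators}, Ann. Physics 356 (2015), 383--416.
\bibitem{LV} T. A. Loring and F. Vides, \emph{Local matrix homotopies and soft tori}, arXiv:1605.06590.
\bibitem{MP} A. McIntosh and A. Pryde, \emph{A functional calculus for several commuting operators}, Indiana Univ. Math. J. 36 (1987), 421--439.
\bibitem{MPR} A. McIntosh, A. Pryde and W. Ricker, \emph{Systems of operator equations and perturbation of spectral subspaces of commuting operators}, Michigan Math. J. 35 (1988), 43--65.
\bibitem{P1} A. J. Pryde, \emph{A Bauer--Fike theorem for commuting tuples of matrices}, Linear Algebra Appl. 173 (1992), 219--229.
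\bibitem{P2} A. J. Pryde, \emph{Inequalities for the joint spectrum of simultaneously triangularizable matrices}, Proc. Centre Math. Appl. Austral. Nat. Univ. 29 (1992), 196--207.
\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., Providence, 2005.
\bibitem{Tang} Q. Tang, \emph{A truncated singular-value bound for spectral variation of normal matrices}, arXiv:2609.09177.
\bibitem{Tr} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012), 389--434.
\bibitem{WY} E. P. Wigner and M. M. Yanase, \emph{Information contents of distributions}, Proc. Natl. Acad. Sci. USA 49 (1963), 910--918.
\bibitem{Wi} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982), 661--692.
\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.
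\end{thebibliography}

\end{document}
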